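\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\te}{\tilde e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Sticky-Reflected Stochastic Heat Equation:\\ White Noise, Uniqueness and Non-Uniqueness in Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sticky-reflected stochastic heat equation on $[0,1]$ driven by space-time white noise has a weak solution and that its law is unique. Existence holds for a class of noises containing white noise, Riesz-correlated noise and all the trace-class noises treated by Konarovskyi. For colored noise, the conjectured uniqueness in law is false in general: it fails for a noise of rank one. The uniqueness proof applies to every non-decreasing noise coefficient vanishing at zero, in particular to $X^\gamma$ with $0<\gamma<1/2$.
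\end{abstract}

\section{Introduction}

This paper is concerned with non-negative continuous solutions of
\begin{equation}\label{main}
\frac{\partial X_t}{\partial t}=\frac12\frac{\partial^2X_t}{\partial u^2}+\lambda\I_{\{X_t=0\}}+f(X_t)+\I_{\{X_t>0\}}Q\dot W_t,\qquad X_0=g,
\end{equation}
on $[0,1]$, under either Neumann or homogeneous Dirichlet boundary conditions. Here $\dot W$ is a space-time white noise and $Q$ is a \emph{bounded} non-negative definite self-adjoint operator on $L_2:=L_2[0,1]$. The functions $\lambda\in L_2$ and $g\in C[0,1]$ are non-negative, with $g(0)=g(1)=0$ in the Dirichlet case. The function $f:[0,\infty)\to\R$ is continuous, grows at most linearly, and $f(0)=0$.

Konarovskyi \cite{K} introduced \eqref{main} as a sticky version of the reflected equation of \cite{NP}. Its one-dimensional model is
\begin{equation}\label{sbm}
dx_t=\lambda\I_{\{x_t=0\}}dt+\I_{\{x_t>0\}}dB_t,
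\end{equation}
which is well posed in law but has no strong solution \cite{Ch,EP,W}. The main theorem of \cite{K} gives a weak solution of \eqref{main} when $Q$ is Hilbert--Schmidt and $\lambda$ vanishes wherever the noise does. A porous medium analog was later constructed in \cite{HKS}. Two problems were posed in \cite{K}: existence for white noise, and uniqueness in law, which was conjectured to hold. We are not aware of an earlier solution of either. The existence argument of \cite{K} uses an It\^o formula involving $\|\partial_uX_t\|^2$, and this quantity is infinite for white noise.

We solve the first problem and show that the answer to the second depends on the noise. Uniqueness holds for white noise and fails for a Hilbert--Schmidt operator $Q$.

The known uniqueness results for $\partial_tX=\frac12\partial_u^2X+\sigma(X)\dot W$ do not reach $\sigma=\I_{(0,\infty)}$. Duality covers $\sigma(x)=\sqrt x$ and, by \cite{M}, $\sigma(x)=x^\gamma$ with $1/2<\gamma<1$. Han \cite{H} treats H\"older coefficients bounded away from zero. Li, Xiong and Yang \cite{LXY} treat $\sigma(x)=\sqrt{xG(u,x)}$ with $G$ bounded, continuous, positive and locally Lipschitz in $u$. For $x^\gamma$ with $\gamma<1/2$, pathwise uniqueness can fail in the presence of immigration \cite{BMP}, and uniqueness in law is recorded as open in \cite{HO}.

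The closest method to our uniqueness proof is that of \cite{LXY}, where the Laplace functional of an arbitrary solution is bounded from both sides with the help of lattice diffusions. The underlying convexity property is due to Cox, Fleischmann and Greven \cite{CFG}; see \cite{JKM} for its use in SPDEs. Our addition is to take the two comparison coefficients to be \emph{translates of each other}. The gap between the bounds then closes by an elementary argument, and no derivative estimates uniform in the mesh are needed.

\subsection{Definition of solution and main results}

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L_2$. Let $\D$ be the set of functions in $C^2[0,1]$ that satisfy the chosen boundary condition. The following notion of solution is that of \cite{K}.

\begin{definition}\label{def}
A continuous random field $X:[0,\infty)\times[0,1]\to[0,\infty)$ with $X_0=g$ is a \emph{weak solution} of \eqref{main} if, for every $\varphi\in\D$,
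\[
M_t(\varphi)=\la X_t-g,\varphi\ra-\int_0^t\Big(\tfrac12\la X_s,\varphi''\ra+\la\lambda\I_{\{X_s=0\}}+f(X_s),\varphi\ra\Big)ds
\]
is an $(\mathcal F^X_t)$-martingale with $[M(\varphi)]_t=\int_0^t\|Q(\I_{\{X_s>0\}}\varphi)\|^2ds$.
\end{definition}

Fix an orthonormal basis $\{e_k\}$ of $L_2$ and put
\[
\psi_k=Qe_k,\qquad \chi^2=\sum_{k\ge1}\psi_k^2\in[0,\infty],\qquad S=\{\chi>0\}.
\]
Up to null sets, $[0,1]\setminus S$ is the largest set $E$ such that $Q(\I_E\varphi)=0$ for all $\varphi$. Thus $S$ does not depend on the basis. Let $P_t$ be the semigroup generated by $\frac12\partial_u^2$ with the chosen boundary condition, and let $p^u_t=p_t(u,\cdot)$ be its kernel. Its eigenfunctions are $\te_0=1$ and $\te_j=\sqrt2\cos\pi ju$ in the Neumann case, and $\te_j=\sqrt2\sin\pi ju$ in the Dirichlet case, $j\ge1$. Set
\[
\rho(\varphi)=\sup\{\|Q(\phi\varphi)\|:\ \phi:[0,1]\to[0,1]\text{ Borel}\}.
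\]

\begin{definition}
The operator $Q$ is \emph{regular} if, for every Borel $\phi:[0,1]\to[0,1]$,
\begin{equation}\label{reg}
\liminf_{s\downarrow0}\frac{\|Q(\phi p^u_s)\|}{\rho(p^u_s)}>0\qquad\text{for a.e. }u\in S\cap\{\phi>0\}.
\end{equation}
\end{definition}

Informally, the noise near a typical point $u$ must not be carried by a set of density zero at $u$.

\begin{proposition}\label{examples}
The following operators are regular:
\begin{enumerate}
\item[(a)] every Hilbert--Schmidt operator $Q$;
\item[(b)] every $Q$ with $Q\te_j=\mu_j\te_j$ and $(\mu_j)$ non-increasing, for instance $Q=(1-\partial_u^2)^{-a}$ with $a\ge0$;
\item[(c)] every $Q$ with $\|Q\varphi\|^2=\la\varphi,\mu*\varphi\ra$, where $\mu$ is a symmetric, non-negative and non-negative definite tempered measure on $\R$, for instance $|u|^{-\beta}du$ with $0<\beta<1$;
\item[(d)] every $Q$ such that $\|Q\cdot\|$ is equivalent to $\|Q'\cdot\|$ for a regular $Q'$, for instance every invertible $Q$.
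\end{enumerate}
\end{proposition}

\begin{theorem}[Existence]\label{exist}
Let $Q$ be regular and let $\lambda=0$ a.e.\ outside $S$. Then \eqref{main} has a weak solution.
\end{theorem}

Case (a) recovers the theorem of \cite{K}. For non-zero $Q$ in (b) or (c), and for invertible $Q$, we have $S=[0,1]$, so there is no restriction on $\lambda$.

\begin{theorem}[White noise]\label{white}
Let $Q$ be the identity. Then \eqref{main} has a weak solution, and all weak solutions have the same law.
\end{theorem}

The uniqueness part is deduced from the next result. Solutions in it are defined as in Definition~\ref{def}, with drift $\lambda$ and with local martingales of quadratic variation $\int_0^t\|\sigma(X_s)\varphi\|^2ds$.

\begin{theorem}[Monotone coefficients]\label{mono}
Let $\sigma:[0,\infty)\to[0,\infty)$ be non-decreasing with $\sigma(0)=0$. On any time interval $[0,T]$, all non-negative continuous weak solutions of
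\begin{equation}\label{sig}
\frac{\partial X_t}{\partial t}=\frac12\frac{\partial^2X_t}{\partial u^2}+\lambda+\sigma(X_t)\dot W_t,\qquad X_0=g,
\end{equation}
have the same law.
\end{theorem}

No continuity of $\sigma$ is assumed. The choice $\sigma(x)=x^\gamma$, $0<\gamma<1/2$, settles the open problem mentioned above on a bounded interval. We do not treat the real line.

\begin{theorem}[Non-uniqueness for colored noise]\label{non}
Take Neumann conditions, $g=0$, $f=0$, a constant $\lambda>0$ and $Q\varphi=\la\varphi,1\ra1$. Then \eqref{main} has a weak solution that is constant in $u$, and another that with positive probability is not. In particular, uniqueness in law fails.
\end{theorem}

\begin{remark}
The assumption on $\lambda$ in Theorem~\ref{exist} cannot be deleted. Let $Q=0$, $g=0$, $f=0$ and $\lambda=1$. By maximal regularity, a solution would have $\partial_tX$ and $\partial^2_uX$ locally in $L_2$, and both vanish a.e.\ on $\{X=0\}$. So this set would be null. Then $X$ would solve the homogeneous heat equation and vanish identically, a contradiction.
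\end{remark}

\begin{remark}
We do not know whether Theorem~\ref{exist} holds for every bounded $Q$. We also leave open uniqueness in law for injective Hilbert--Schmidt $Q$, and the expected failure of pathwise uniqueness for white noise.
\end{remark}

\subsection{Key ideas}

The three arguments are easiest to describe using \eqref{sbm}.

\emph{Step I. No noise at zero.} As in \cite{K}, we replace the indicator by Lipschitz functions, and must show that the limiting noise vanishes on the zero set. Write $x_t=x_{t-h}+O(h)+G_h$, where $G_h$ is a martingale increment. For small $h$, the event $\{x_t=0\}$ is almost determined at time $t-h$. On this event $G_h$ is therefore both centered and almost determined by the past, so its variance is $o(h)$. The argument uses one space point at a time and no spatial derivative. Looking back over a short time is an idea familiar from \cite{FP}.

\emph{Step II. Two translated coefficients.} For white noise, Girsanov's theorem turns the drift into the constant $\lambda$. We place the noise coefficient between smooth functions $\sigma_-$ and $\sigma_+=\sigma_-(\cdot+3\eps)$. Convex functionals of any solution then lie between those of the diffusions $y^-$ and $y^+$ with these coefficients. These diffusions have equal means, and $y^++3\eps\ge y^-$ by pathwise comparison. Hence $\E|y^+_t-y^-_t|\le6\eps$.

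\emph{Step III. Two cutoffs.} For rank-one noise we use very different cutoffs on the two halves of $[0,1]$. Since \eqref{sbm} has no strong solution, the two halves differ by order $t$ in mean. The heat flow can reduce this difference only by $O(t^2)$.

\medskip
\emph{Content of the paper.} Steps I, II and III are carried out in Sections~\ref{s2}, \ref{s3} and~\ref{s4}. The appendix proves Proposition~\ref{examples} and a linear approximation lemma.

\subsection{Preliminaries}

Put $p^u_t=0$ for $t\le0$. On a bounded time interval $[0,T]$,
\begin{equation}\label{ker}
\|p^u_t\|^2\le Ct^{-1/2},\qquad \int_0^T\|p^u_{t-s}-p^v_{t'-s}\|^2ds\le C\big(|t-t'|^{1/2}+|u-v|\big).
\end{equation}
Let $\gamma^u_t$ be the Gaussian density with mean $u$ and variance $t$. The method of images gives $p^u_t\le C\gamma^u_t$ for $t\le1$. At every Lebesgue point $u\in(0,1)$ of $\phi\in L_2$, we have $P_t\phi(u)\to\phi(u)$ and $\la p^u_t,|\phi-\phi(u)|\ra\to0$ as $t\downarrow0$.

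A \emph{martingale noise with bound $K$} is a linear family $M(\varphi)$, $\varphi\in L_2$, of continuous martingales starting from $0$ with $d[M(\varphi)]_t\le K^2\|\varphi\|^2dt$. Suppose that a continuous adapted field $Z$ satisfies $Z_0=g$ and
\[
d\la Z_t,\varphi\ra=\big(\tfrac12\la Z_t,\varphi''\ra+\la b_t,\varphi\ra\big)dt+dM_t(\varphi),\qquad\varphi\in\D.
\]
Expansion in the basis $\{\te_j\}$ gives the mild form
\begin{equation}\label{mild}
Z_t(u)=P_tg(u)+V_t(u),\qquad V_t(u)=\int_0^t\la p^u_{t-s},b_s\,ds+dM_s\ra.
\end{equation}
By \eqref{ker} and the Burkholder--Davis--Gundy inequality, for $\alpha\ge2$,
\begin{equation}\label{hol}
\E|V_t(u)-V_{t'}(v)|^\alpha\le C\Big(K^\alpha+\E\int_0^T\|b_s\|^\alpha ds\Big)\big(|t-t'|^{1/2}+|u-v|\big)^{\alpha/2}.
\end{equation}
If also $\|b_s\|\le K(1+\|Z_s\|_\infty)$, then Kolmogorov's criterion, stopping and Gronwall's lemma give
\begin{equation}\label{mom}
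\E\sup_{t\le T}\|Z_t\|_\infty^\alpha\le C(\alpha,T,K,\|g\|_\infty).
\end{equation}
If the equation holds only up to a stopping time, \eqref{mom} holds up to that time.

We also use the variational It\^o formula \cite{P}. Let $dZ=(\frac12Z''+b)dt+\sum_{k\le n}h_k\,dB_k$ with $Z_0\in L_2$ and $b,h_k\in L_2(\Omega\times[0,T]\times[0,1])$. Let $\Psi\in C^2(\R)$ be convex with $\Psi'(0)=0$ and $\Psi''$ bounded. Let $0\le\varphi\in C^2[0,1]$ satisfy $\varphi'(0)=\varphi'(1)=0$. Dropping the non-positive gradient term, we get
\begin{multline}\label{ito}
\E\la\Psi(Z_t),\varphi\ra\le\la\Psi(Z_0),\varphi\ra+\frac12\E\int_0^t\la\Psi(Z_s),\varphi''\ra ds\\
+\E\int_0^t\Big\la\Psi'(Z_s)b_s+\frac12\Psi''(Z_s)\sum_kh_k^2(s),\varphi\Big\ra ds.
\end{multline}

\section{Existence of solutions}\label{s2}

Throughout this section the assumptions of Theorem~\ref{exist} are in force.

\subsection{Approximating equations and tightness}

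Let $\kappa(x)=\min(x^+,1)$. Take Borel functions $\eps_n:[0,1]\to(0,\infty)$ with $\inf\eps_n>0$ and $\sup\eps_n\to0$. Their dependence on $u$ is needed only in Section~\ref{s4}. Take Lipschitz functions $f_n$ that vanish on $(-\infty,0]$, have linear growth uniformly in $n$, and converge to $f$ locally uniformly on $[0,\infty)$. With independent Brownian motions $B_k$, consider
\begin{equation}\label{app}
\begin{split}
dX^n_t&=\Big(\tfrac12\partial_u^2X^n_t+\lambda(1-\theta^n_t)+f_n(X^n_t)\Big)dt+\sum_{k\le n}\theta^n_t\psi_k\,dB_k(t),\\
\theta^n_t&=\kappa(X^n_t/\eps_n),\qquad X^n_0=g.
\end{split}
\end{equation}
The coefficients are Lipschitz from $C[0,1]$ to $L_2$, so Picard iteration gives a unique continuous mild solution. Apply \eqref{ito} with $\varphi=1$ and with a function $\Psi$ that vanishes exactly on $[0,\infty)$. On $\{X^n<0\}$ the noise is zero and the drift equals $\lambda\ge0$. Hence $X^n\ge0$.

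Let $\Pi_n$ be the orthogonal projection onto the span of $e_1,\dots,e_n$. The martingale noise in \eqref{app} has quadratic variation $\int_0^t\|\Pi_nQ(\theta^n_s\varphi)\|^2ds$, so it has bound $\|Q\|$. By \eqref{hol} and \eqref{mom}, the sequence $X^n$ is tight in $C([0,\infty)\times[0,1])$. The $\theta^n$ lie in the set of measurable functions $[0,\infty)\times[0,1]\to[0,1]$, which is compact and metrizable in the weak-$*$ topology of $L_\infty$. By the theorems of Prokhorov and Skorokhod, after passing to a subsequence we may assume that
\[
(X^n,\theta^n)\to(X,\theta)\quad\text{a.s.}
\]
The limit $X$ is non-negative and satisfies \eqref{mom}. We fix a jointly measurable version of $\theta$.

\subsection{The noise vanishes on the zero set}

\begin{lemma}\label{zero}
Almost surely, $\theta_t(u)=0$ for a.e.\ $(t,u)$ such that $u\in S$ and $X_t(u)=0$.
\end{lemma}

\begin{proof}
Fix $u\in(0,1)$ that is a Lebesgue point of some $\psi_k$ with $\psi_k(u)\ne0$. Almost every point of $S$ is of this kind. Put
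\[
q(s)=\rho(p^u_s)^2,\qquad v(h)=\int_0^hq(s)\,ds.
\]
By \eqref{ker}, $v$ is finite. Since $q(s)\ge(P_s\psi_k(u))^2$, we have $q>0$ near zero and $v(h)\ge ch$ for small $h$.

\emph{1. The martingale increment.} Fix $t>0$. For $0<h<t$ define
\[
G_h=X_t(u)-P_hX_{t-h}(u)-\int_{t-h}^t\la p^u_{t-s},\lambda(1-\theta_s)+f(X_s)\ra ds.
\]
Define $G^n_h$ in the same way from $X^n,\theta^n,f_n$. Then $G^n_h\to G_h$ a.s. By the mild form of \eqref{app}, $G^n_h$ is a stochastic integral over $[t-h,t]$ with quadratic variation
\[
\int_0^h\|\Pi_nQ(\theta^n_{t-s}p^u_s)\|^2ds\le v(h).
\]
In particular, $\E(G^n_h)^4\le Cv(h)^2$. The function $s\mapsto\Pi_nQ(\theta^n_{t-s}p^u_s)$ converges weakly in $L_2([0,h],L_2)$ to $s\mapsto Q(\theta_{t-s}p^u_s)$.

Let $\mathcal G_h$ be the $\sigma$-algebra generated by $X_s$, $s\le t-h$, and put $\xi_h=G_h/\sqrt{v(h)}$. Uniform integrability, weak lower semicontinuity of the norm and Fatou's lemma give
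\begin{equation}\label{three}
\E\xi_h^4\le C,\qquad\E[\zeta\xi_h]=0,\qquad
\E[\zeta\xi_h^2]\ge\E\Big[\frac{\zeta}{v(h)}\int_0^h\|Q(\theta_{t-s}p^u_s)\|^2ds\Big].
\end{equation}
Here $\zeta\ge0$ is at first a bounded continuous functional of $X$ on $[0,t-h]$. By density, \eqref{three} extends to all bounded $\mathcal G_h$-measurable $\zeta\ge0$. In particular, $\E[\xi_h\mid\mathcal G_h]=0$.

\emph{2. The increment is small on the zero set.} Let
\[
\Gamma=\{X_t(u)=0\},\qquad\Gamma_h=\{\p(\Gamma\mid\mathcal G_h)>1/2\}.
\]
By continuity of $X$, the event $\Gamma$ belongs to $\bigvee_h\mathcal G_h$. Martingale convergence therefore gives $\p(\Gamma\triangle\Gamma_h)\to0$ as $h\downarrow0$.

On $\Gamma$ we have $\xi_h=m_h+r_h$, where $m_h=-P_hX_{t-h}(u)/\sqrt{v(h)}$ is $\mathcal G_h$-measurable. By \eqref{ker},
\[
|r_h|\le C\frac{h^{3/4}}{\sqrt{v(h)}}\Big(1+\sup_{s\le t}\|X_s\|_\infty\Big),
\]
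so $r_h\to0$ in $L_4(\Omega)$. It follows that
\[
\E[\I_{\Gamma_h}m_h^4]\le2\E[\I_\Gamma m_h^4]\le C.
\]
Thus $\I_{\Gamma_h}(\xi_h-m_h)$ is bounded in $L_4(\Omega)$. It tends to zero in probability, hence in $L_2(\Omega)$. Since $\xi_h$ is conditionally centered,
\begin{equation}\label{small}
\E[\I_{\Gamma_h}\xi_h^2]=\E[\xi_h\I_{\Gamma_h}(\xi_h-m_h)]\to0.
\end{equation}

\emph{3. Conclusion.} Write $R_s(\phi)=\|Q(\phi p^u_s)\|^2/q(s)\in[0,1]$. Use \eqref{three} with $\zeta=\I_{\Gamma_h}$ together with \eqref{small}, and then replace $\Gamma_h$ by $\Gamma$. For every $t>0$ this gives
\[
\frac1{v(h)}\int_0^hq(s)\,\E\big[\I_{\{X_t(u)=0\}}R_s(\theta_{t-s})\big]ds\to0,\qquad h\downarrow0.
\]
Integrate over $t\in[a,b]$, where $0<a<b$. The resulting weighted averages in $s$ tend to zero, so there is a sequence $s_i\downarrow0$ with
\[
\E\int_a^b\I_{\{X_t(u)=0\}}R_{s_i}(\theta_{t-s_i})\,dt\to0.
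\]
Translations of $t\mapsto\I_{\{X_t(u)=0\}}$ are continuous in $L_1$, and $R_s\le1$. After a change of variable we may therefore replace $\theta_{t-s_i}$ by $\theta_t$. By Fatou's lemma,
\[
\I_{\{X_t(u)=0\}}\liminf_{s\downarrow0}R_s(\theta_t)=0\qquad dt\otimes\p\text{-a.e.}
\]
This holds for a.e.\ $u\in S$. Fubini's theorem and \eqref{reg} with $\phi=\theta_t$ finish the proof.
\end{proof}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem~\ref{exist}]
On $\{X>0\}$ we have $\theta^n\to1$ pointwise. On $\{X=0,\ u\in S\}$ the functions $\theta^n$ are non-negative and, by Lemma~\ref{zero}, tend weakly to zero. Hence they tend to zero there locally in $L_1$. Therefore
\begin{equation}\label{strong}
\I_S\theta^n\to\I_S\I_{\{X>0\}}\quad\text{in }L_1([0,T]\times[0,1])\text{ for all }T,\text{ a.s.}
\end{equation}
We have $\lambda=\lambda\I_S$ and $Q\varphi=Q(\I_S\varphi)$. So, for $\varphi\in\D$, the martingales $M^n(\varphi)$ of \eqref{app} converge a.s.\ to the process $M(\varphi)$ of Definition~\ref{def}, and
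\[
[M^n(\varphi)]_t\to\int_0^t\|Q(\I_{\{X_s>0\}}\varphi)\|^2ds.
\]
All moments of $M^n_t(\varphi)$ are bounded in $n$. Hence the martingale identities for $M^n(\varphi)$ and $M^n(\varphi)^2-[M^n(\varphi)]$, tested against bounded continuous functionals of the past of $X^n$, pass to the limit. Thus every limit point of $X^n$ is a weak solution.
\end{proof}

\section{Uniqueness in law for white noise}\label{s3}

\subsection{Two finite particle systems}

For $N\ge2$, divide $[0,1]$ into intervals $I_1,\dots,I_N$ of length $1/N$ with midpoints $u_k=(k-\frac12)/N$. Define a matrix $A$ by
\[
(Ax)_k=\tfrac12N^2(x_{k+1}+x_{k-1}-2x_k),\qquad x_0=\pm x_1,\quad x_{N+1}=\pm x_N,
\]
with the plus sign for Neumann and the minus sign for Dirichlet conditions. The off-diagonal entries of $A$ are non-negative, and $A\mathbf1\le0$, where $\mathbf1=(1,\dots,1)$. Put $\lambda_k=N\la\lambda,\I_{I_k}\ra$ and $g^N=(g(u_k))_k$.

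Fix $\eps\in(0,1)$ and $K>\|g\|_\infty$, and let $\sigma_K(x)=\sigma(x^+\wedge K)$. Take a smooth probability density $\eta$ supported in $[\eps,2\eps]$ and set
\[
\sigma_-=\sigma_K*\eta,\qquad\sigma_+(x)=\sigma_-(x+3\eps).
\]
These functions are smooth, and they are bounded together with all their derivatives. By monotonicity,
\begin{equation}\label{sand}
\sigma_-(x)\le\sigma_K(y)\le\sigma_+(x)\qquad\text{whenever }|x-y|\le\eps.
\end{equation}
With independent Brownian motions $w_k$, let $Y^\pm$ solve
\[
dY^\pm_k=\big((AY^\pm)_k+\lambda_k\big)dt+\sqrt N\sigma_\pm(Y^\pm_k)\,dw_k,\qquad Y^\pm(0)=x\in\R^N.
\]

Fix a smooth, positive, decreasing, convex function $\Phi$ on $\R$ whose derivatives of all positive orders are bounded and such that $\Phi(r)=e^{-r}$ for $r\ge0$. For a fixed non-negative $\varphi\in C[0,1]$, put
\[
F(x)=\Phi\Big(\frac1N\sum_k\varphi(u_k)x_k\Big),\qquad U_\pm(t,x)=\E F(Y^\pm(t)).
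\]
The constants $C_1=\|\Phi'\|_\infty\|\varphi\|_\infty$ and $C_2=\Phi(-\|\varphi\|_\infty)\ge1$ do not depend on $N$, $K$ or $\eps$.

By smooth dependence on the initial point \cite{Ku}, the functions $U_\pm$ have bounded spatial derivatives of all positive orders on $[0,T]\times\R^N$. They solve
\begin{equation}\label{kol}
\partial_tU_\pm=\mathcal L_\pm U_\pm,\qquad
\mathcal L_\pm=\sum_k\big((Ax)_k+\lambda_k\big)\partial_k+\frac N2\sum_k\sigma_\pm^2(x_k)\partial_k^2.
\end{equation}

\begin{lemma}\label{U}
For all $t\le T$ and $x\in\R^N$:
\begin{enumerate}
\item[(i)] $\partial_i\partial_jU_\pm(t,x)\ge0$ for all $i,j$;
\item[(ii)] $|U_+(t,x)-U_-(t,x)|\le6C_1\eps$;
\item[(iii)] $U_-(t,x)\le C_2$ if $x\ge-\mathbf1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the convexity property of \cite{CFG}; we include a proof. Drop the sign $\pm$, and write $c=N\sigma_\pm^2$ and $H_{ij}=\partial_i\partial_jU$. Differentiating \eqref{kol} twice gives
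\[
\partial_tH_{ij}=\mathcal L_{ij}H_{ij}+\sum_k(A_{ki}H_{kj}+A_{kj}H_{ik})+\tfrac12\delta_{ij}c''(x_i)H_{ij},
\]
where $\mathcal L_{ij}=\mathcal L+\frac12c'(x_i)\partial_i+\frac12c'(x_j)\partial_j$ generates a diffusion with Lipschitz coefficients. The zero-order coefficients are bounded. Those that couple $H_{ij}$ to other entries are non-negative. For large $a$, the functions $\tilde H_{ij}=e^{at}H_{ij}$ therefore solve a system in which all zero-order coefficients are non-negative. Moreover, $\tilde H_{ij}(0,\cdot)=\partial_i\partial_jF\ge0$.

Apply It\^o's formula to $\tilde H_{ij}(t-s,\cdot)$ along the diffusion generated by $\mathcal L_{ij}$. It shows that the bounded function $m(t)=\max_{i,j}\sup_x\tilde H_{ij}(t,x)^-$ satisfies $m(t)\le C\int_0^tm(s)ds$. Hence $m=0$.

For (ii) and (iii) we use the following fact. If
\[
dD_k=((AD)_k+b_k)dt+h_k\,dw_k,\qquad b_k\ge0,\quad|h_k|\le C|D_k|,\quad D(0)\ge0,
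\]
then $D\ge0$ at all times. Indeed, since the off-diagonal entries of $A$ are non-negative, the drift of $\sum_k(D_k^-)^3$ is at most a constant times this sum, and Gronwall's lemma applies.

(ii) Let $D=Y^++3\eps\mathbf1-Y^-$. It satisfies the above equation with $b=-3\eps A\mathbf1\ge0$ and
\[
h_k=\sqrt N\big(\sigma_-(Y^-_k+D_k)-\sigma_-(Y^-_k)\big).
\]
Hence $D\ge0$. The means of $Y^+$ and $Y^-$ solve the same linear differential equation, so $\E D_k(t)=3\eps$. Therefore $\E|Y^+_k(t)-Y^-_k(t)|\le6\eps$ for every $k$, which gives (ii).

(iii) Since $\sigma_-(-1)=0$, the same fact applies to $D=Y^-+\mathbf1$. Thus $Y^-\ge-\mathbf1$ and $F(Y^-(t))\le C_2$.
\end{proof}

\subsection{Comparison with an arbitrary weak solution}

\begin{proof}[Proof of Theorem~\ref{mono}]
Let $X$ be a solution of \eqref{sig} on $[0,T]$, and let
\[
\tau_K=\inf\{t:\|X_t\|_\infty\ge K\}\wedge T.
\]
The local martingales of $X$, stopped at $\tau_K$, extend by isometry to a martingale noise $M$ with bound $\sigma(K)$. Use this noise to drive the \emph{linear} system
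\begin{equation}\label{lin}
d\hat x_k=\big((A\hat x)_k+\lambda_k\big)dt+N\,dM_t(\I_{I_k}),\qquad\hat x(0)=g^N.
\end{equation}
Put
\[
\tau=\tau_K\wedge\inf\Big\{t:\max_k\sup_{u\in I_k}|\hat x_k(t)-X_t(u)|\ge\eps\Big\}.
\]
Up to time $\tau_K$, $X$ is given by \eqref{mild} with $b=\lambda$. Lemma~\ref{lattice} therefore yields
\begin{equation}\label{tau}
\limsup_{N\to\infty}\p(\tau<T)\le\p(\tau_K<T).
\end{equation}

Because the noise is white, the martingale parts of the coordinates $\hat x_k$ are orthogonal. For $t<\tau$, \eqref{sand} gives
\[
N\sigma_-^2(\hat x_k(t))\le\frac{d[\hat x_k]_t}{dt}=N^2\int_{I_k}\sigma_K^2(X_t(u))\,du\le N\sigma_+^2(\hat x_k(t)).
\]
By It\^o's formula and \eqref{kol}, the drift of $U_\pm(T-t,\hat x(t))$ equals
\[
\frac12\sum_k\partial_k^2U_\pm(T-t,\hat x(t))\Big(\frac{d[\hat x_k]_t}{dt}-N\sigma_\pm^2(\hat x_k(t))\Big).
\]
By Lemma~\ref{U}(i), after stopping at $\tau$ we obtain a submartingale for $U_-$ and a supermartingale for $U_+$. Note that $\hat x(\tau)\ge-\mathbf1$ and $U_+\ge0$. With Lemma~\ref{U}(iii), we get
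\[
U_-(T,g^N)-C_2\,\p(\tau<T)\le\E\big[F(\hat x(T));\tau=T\big]\le U_+(T,g^N).
\]
On $\{\tau=T\}$ we have $|F(\hat x(T))-e^{-\la X_T,\varphi\ra}|\le C_1\eps+o(1)$ as $N\to\infty$. The $o(1)$ term is deterministic, since $\|X_T\|_\infty\le K$ and $\varphi$ is uniformly continuous. Combining this with Lemma~\ref{U}(ii) and \eqref{tau}, we obtain
\[
\limsup_{N\to\infty}\Big|\E e^{-\la X_T,\varphi\ra}-U_-(T,g^N)\Big|\le7C_1\eps+C_2\,\p(\tau_K<T).
\]
The numbers $U_-(T,g^N)$ do not depend on the solution. Apply the estimate to two solutions, and let $\eps\to0$ and $K\to\infty$. The two Laplace functionals at time $T$ coincide. The same argument applies at each earlier time and to each initial condition. So the one-dimensional time marginals are determined by $g$.

We finish with the usual conditioning argument \cite[Chapter~6]{SV}. Suppose that $(X_{t_1},\dots,X_{t_m})$, $t_1<\dots<t_m$, has the same law for two solutions. Given this vector, the regular conditional law of $X_{t_m+\cdot}$ is a.s.\ the law of a solution started from $X_{t_m}$. Hence the conditional laws of $X_{t_{m+1}}$ agree for $t_{m+1}>t_m$. By induction, all finite-dimensional distributions agree.
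\end{proof}

\subsection{Removing the discontinuous drift}

\begin{proof}[Proof of Theorem~\ref{white}]
Existence follows from Theorem~\ref{exist} and Proposition~\ref{examples}(b). Let $\p$ be the law of a solution on $C([0,T]\times[0,1])$. The martingales of Definition~\ref{def} form an orthogonal martingale measure $M$ with intensity $\I_{\{X_t(u)>0\}}du\,dt$. Put
\[
a_t=(\lambda-f(X_t))\I_{\{X_t>0\}},\qquad
\Lambda_t=\exp\Big(\int_0^t\la a_s,dM_s\ra-\frac12\int_0^t\|a_s\|^2ds\Big).
\]
Since $f(0)=0$,
\[
\lambda\I_{\{X_t=0\}}+f(X_t)+a_t=\lambda.
\]
With $\tau_K$ as above, $\Lambda_{\cdot\wedge\tau_K}$ is a martingale by Novikov's criterion. Under $\Lambda_{\tau_K}\p$, Girsanov's theorem shows that $X$ solves \eqref{sig} with $\sigma=\I_{(0,\infty)}$ up to time $\tau_K$. By \eqref{mom}, $\E[\Lambda_{\tau_K};\tau_K<T]\to0$ as $K\to\infty$. Hence $\E\Lambda_T=1$.

Under $\tilde\p=\Lambda_T\p$, the process $X$ solves \eqref{sig} on $[0,T]$, with martingale measure $\tilde M=M-\int_0^\cdot a_s\,ds$. By Theorem~\ref{mono}, $\tilde\p$ does not depend on the choice of $\p$. Finally,
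\[
\frac{d\p}{d\tilde\p}=\exp\Big(-\int_0^T\la a_s,d\tilde M_s\ra-\frac12\int_0^T\|a_s\|^2ds\Big).
\]
Both $a$ and $\tilde M$ are fixed adapted functionals of $X$, so this density is determined by $\tilde\p$. Thus $\p$ is unique.
\end{proof}

\begin{remark}
For white noise, the whole sequence \eqref{app} therefore converges in law, whatever cutoffs are chosen. The limit is sticky: for every $T>0$, its zero set in $[0,T]\times[0,1]$ has positive Lebesgue measure with positive probability. Otherwise the non-negative variable $X_T(1/2)$ would be a non-degenerate Gaussian under $\tilde\p$.
\end{remark}

\section{Non-uniqueness for colored noise}\label{s4}

We use the following theorem of Warren \cite{W}, in the form given in \cite[Theorem~1.1]{HCA}. Let $(x,B)$ be a weak solution of \eqref{sbm} with $x_0=0$, and let $B^*_t=B_t-\min_{s\le t}B_s$. Then, conditionally on $B$, the variable $x_t$ has the law of $(B^*_t-\mathbf e)^+$, where $\mathbf e$ is an independent exponential variable of rate $2\lambda$. Comparing two approximations driven by the same noise is a device from \cite{GK}.

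\begin{proof}[Proof of Theorem~\ref{non}]
Take $e_1=1$ and $f_n=0$. Then $\psi_1=1$ and $\psi_k=0$ for $k\ge2$, so \eqref{app} is driven by the single Brownian motion $B=B_1$. For $\delta>0$, let $x^\delta$ be the strong solution of
\[
dx^\delta_t=\lambda\big(1-\kappa(x^\delta_t/\delta)\big)dt+\kappa(x^\delta_t/\delta)\,dB_t,\qquad x^\delta_0=0.
\]

\emph{1. The constant solution.} If $\eps_n$ is a constant $\delta$, then $X^n=x^\delta$. By Section~\ref{s2}, along a sequence $\delta\to0$ the pair $(x^\delta,B)$ converges in law to a pair $(x,B)$, and $X_t(u)=x_t$ solves \eqref{main}. By \eqref{strong}, the martingale part $m$ of $x$ satisfies $[m]_t=[m,B]_t=\int_0^t\I_{\{x_s>0\}}ds$ in the joint filtration. Hence $m=\int\I_{\{x>0\}}dB$, and $(x,B)$ solves \eqref{sbm}.

\emph{2. Two cutoffs that stay apart.} Let $y$ be any integrable function of $B$. Let $x'_t$ be a copy of $x_t$ that is conditionally independent of it given $B$. Warren's theorem gives
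\begin{align*}
\E|x_t-y|&\ge\tfrac12\E|x_t-x'_t|\ge\E\big[x_t\I_{\{x'_t=0\}}\big]\\
&=\E\Big[e^{-2\lambda B^*_t}\int_0^{B^*_t}(1-e^{-2\lambda r})\,dr\Big]\ge\lambda\,\E\big[(B^*_t)^2e^{-4\lambda B^*_t}\big].
\end{align*}
Since $B^*_t$ has the law of $\sqrt t\,|B(1)|$, the right-hand side is at least $\frac34\lambda t$ for small $t$.

Choose a non-negative $\varphi\in C^2[0,1]$ with support in $(0,\frac12)$ and integral one, and let $\tilde\varphi(u)=\varphi(1-u)$. Fix $t>0$ so small that the last bound holds and $t\|\varphi''\|_\infty\le\frac14$. The variable $y=x^{1/n}_t$ can be approximated in $L_1$ by bounded continuous functions of $B$. So along the sequence of part~1 we have $\liminf\E|x^\delta_t-y|\ge\E|x_t-y|$. We can therefore choose $\delta_n\le1/n$ with
\begin{equation}\label{apart}
\E\big|x^{1/n}_t-x^{\delta_n}_t\big|\ge\lambda t/2.
\end{equation}

\emph{3. The non-constant solution.} Let $X^n$ solve \eqref{app} with $\eps_n=1/n$ on $[0,\frac12)$ and $\eps_n=\delta_n$ on $[\frac12,1]$. Put $Z=X^n-x^{1/n}$. On the support of $\varphi$, the noise coefficient of $Z$ is $h=\kappa(nX^n)-\kappa(nx^{1/n})$ and its drift is $b=-\lambda h$. Thus $|h|\le n|Z|$ and $Zb\le0$ there.

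Apply \eqref{ito} with $\Psi(r)=\sqrt{r^2+a^2}-a$. Since $r^2\Psi''(r)\le a$, letting $a\downarrow0$ gives
\[
\E\la|Z_t|,\varphi\ra\le\frac12\|\varphi''\|_\infty\int_0^t\E\la|Z_s|,1\ra ds\le\frac12\|\varphi''\|_\infty\lambda t^2\le\frac{\lambda t}8.
\]
Here we used that $X^n$ and $x^{1/n}$ are non-negative, with $\E\la X^n_s,1\ra\le\lambda s$ and $\E x^{1/n}_s\le\lambda s$. In the same way, $\E\la|X^n_t-x^{\delta_n}_t|,\tilde\varphi\ra\le\lambda t/8$. Together with \eqref{apart}, this yields
\[
\E\big|\la X^n_t,\varphi-\tilde\varphi\ra\big|\ge\lambda t/4\qquad\text{for all }n.
\]
By \eqref{mom}, the inequality passes to any limit point $X$ of $X^n$. Such an $X$ is a weak solution by Section~\ref{s2}. Since $\varphi-\tilde\varphi$ has integral zero, $X_t$ is non-constant with positive probability.
\end{proof}

\appendix
\section{Auxiliary statements}

\begin{proof}[Proof of Proposition~\ref{examples}]
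We may assume $Q\ne0$. Fix a Borel function $\phi:[0,1]\to[0,1]$.

(a) Here $\chi\in L_2$. Minkowski's inequality gives $\rho(p^u_s)\le P_s\chi(u)$, and $P_s\chi(u)\to\chi(u)$ a.e. By Fatou's lemma, for a.e.\ $u$,
\[
\liminf_{s\downarrow0}\|Q(\phi p^u_s)\|^2=\liminf_{s\downarrow0}\sum_k\big(P_s(\phi\psi_k)(u)\big)^2\ge\phi(u)^2\chi(u)^2.
\]
This proves \eqref{reg}.

In (b) and (c), let $u\in(0,1)$ be a Lebesgue point of $\phi$, and let $s\le1$. Constants may depend on $u$.

(b) Put $J=\lceil s^{-1/2}\rceil$ and $\Sigma=\sum_{j\le J}\mu_j^2$. Splitting the spectrum at $J$ and using \eqref{ker}, we get
\[
\rho(p^u_s)^2\le2\Sigma+\mu_J^2\|p^u_s\|^2\le C\Sigma.
\]
As $s\downarrow0$, uniformly in $j$,
\[
\la\phi p^u_s,\te_j\ra=\phi(u)e^{-\pi^2j^2s/2}\te_j(u)+o(1).
\]
The addition formula for the sine gives $|\te_j(u)|+|\te_{j+1}(u)|\ge\sin\pi u>0$. Also, the first eigenfunction does not vanish at $u$. Since $(\mu_j)$ is non-increasing, it follows that $\sum_{j\le J}\mu_j^2\te_j(u)^2\ge c\Sigma$. For $j\le J$ we have $j^2s\le4$. Therefore $\|Q(\phi p^u_s)\|\ge(c\phi(u)-o(1))\sqrt\Sigma$, which proves \eqref{reg}.

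(c) Extend functions on $[0,1]$ by zero. Put $\mathcal E(h_1,h_2)=\int_\R h_1(\mu*h_2)$ and
\[
w(s)=\mathcal E(\gamma^u_s,\gamma^u_s)=\int\gamma^0_{2s}\,d\mu.
\]
By the Bochner--Schwartz theorem, $w$ is non-increasing. Since $\mu\ge0$ and $p^u_s\le C\gamma^u_s$, we have $\rho(p^u_s)^2\le Cw(s)$.

For $|v-u|\le\sqrt s$ and all $z$, we have $\gamma^u_{4s}(v-z)\ge c\gamma^0_{2s}(z)$. Hence $(\mu*\gamma^u_{4s})(v)\ge cw(s)$ for such $v$. The Cauchy--Schwarz inequality for $\mathcal E$ now gives
\[
\|Q(\phi p^u_s)\|\ge\frac{\mathcal E(\phi p^u_s,\gamma^u_{4s})}{\sqrt{w(4s)}}\ge c\sqrt{w(s)}\int_{|v-u|\le\sqrt s}\phi(v)p^u_s(v)\,dv.
\]
The last integral converges to $\phi(u)\int_{-1}^1\gamma^0_1$, and \eqref{reg} follows.

(d) Equivalent seminorms have the same set $S$, and they change the ratio in \eqref{reg} by a bounded factor.
\end{proof}

The last lemma is a linear version of the usual lattice approximation; compare \cite{G}.

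\begin{lemma}\label{lattice}
Let $M$ be a martingale noise with a finite bound. Let $Z$ be the continuous field given by \eqref{mild} with $b=\lambda$, and let $\hat x$ solve \eqref{lin}. Then, as $N\to\infty$,
\[
\sup_{t\le T}\max_k\sup_{u\in I_k}|\hat x_k(t)-Z_t(u)|\to0\quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
Let $j$ range over $0,\dots,N-1$ in the Neumann case and over $1,\dots,N$ in the Dirichlet case. The vectors $(\te_j(u_k))_k$ form an eigenbasis of $A$, with eigenvalues $-\nu^N_j$, where
\[
2j^2\le\nu^N_j=2N^2\sin^2\frac{\pi j}{2N}\le\frac{\pi^2j^2}2.
\]
Let $\te^N_j$ be the step function equal to $\te_j(u_k)$ on $I_k$. These functions are orthogonal in $L_2$, and $\|\te^N_j\|^2\in\{1,2\}$. Put $p^{N,u}_t=0$ for $t\le0$, and define
\[
p^{N,u}_t=\sum_je^{-\nu^N_jt}\te_j(u)\frac{\te^N_j}{\|\te^N_j\|^2}\quad(t>0),\qquad
V^N_t(u)=\int_0^t\la p^{N,u}_{t-s},\lambda\,ds+dM_s\ra.
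\]
Then $\hat x_k(t)=(e^{tA}g^N)_k+V^N_t(u_k)$.

By orthogonality,
\[
\int_0^T\|p^{N,u}_{t-s}-p^{N,v}_{t'-s}\|^2ds\le C|t-t'|+C\sum_{j\ge1}\min\big\{j^{-2},\,|u-v|^2+|t-t'|\big\}.
\]
The right-hand side is at most $C(|t-t'|^{1/2}+|u-v|)$. Thus $V^N$ satisfies \eqref{hol} uniformly in $N$, and $V^N-V$ is tight in $C([0,T]\times[0,1])$.

Each term of the series for $p^{N,u}$ converges to the corresponding term for $p^u$. The terms with $j>J$ have total squared norm at most $C/J$ in $L_2([0,T],L_2)$. Hence $\int_0^T\|p^{N,u}_s-p^u_s\|^2ds\to0$, and $V^N_t(u)\to V_t(u)$ in $L_2(\Omega)$ for each $(t,u)$. By tightness, $V^N\to V$ uniformly in probability.

Finally, $\sup_{t\le T}\max_k|(e^{tA}g^N)_k-P_tg(u_k)|\to0$ when $g$ is a finite combination of eigenfunctions. Such combinations approximate the given $g$ uniformly, and both $e^{tA}$ and $P_t$ are contractions in the supremum norm. So this convergence holds in general. Uniform continuity of $Z$ completes the proof.
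\end{proof}

\end{document}
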